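\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\epsilon}

\title[Manifolds with no cscK metric in any K\"ahler class]{On projective manifolds with no constant scalar curvature K\"ahler metric in any K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projective manifold of dimension at least three with a polyhedral K\"ahler cone has a smooth projective modification on which no K\"ahler class contains a constant scalar curvature, or even extremal, K\"ahler metric. Such manifolds therefore exist in every Kodaira dimension, in particular of general type. All their polarisations are log $K$-unstable for every boundary whose normalised degree is below a prescribed bound. We also construct, in every dimension at least three, a rational manifold on which every K\"ahler metric has negative total scalar curvature. Hence a uniruled manifold need not carry a K\"ahler metric of positive scalar curvature.
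\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The existence of a constant scalar curvature K\"ahler (cscK) metric in a given ample class is now known to be an algebraic condition. Building on the estimates of Chen--Cheng \cite{CC}, Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ} found stability criteria for it. Trusiani \cite{Tr} proved that it is equivalent to uniform $K$-stability modulo automorphisms, and Liu \cite{Liu} showed that $K$-polystability is not enough. None of these results says whether a given manifold has any stable class.

A canonical metric can always be found if singularities are allowed. Aoi--Hashimoto--Zheng \cite[Theorem 1.10]{AHZ} proved that, for any polarised manifold $(X,L)$ and any $0<\beta<1$, there is a cscK cone metric of angle $2\pi\beta$ along a generic divisor $D\in|kL|$, once $k$ is large. In this article we ask whether the divisor can be dispensed with if one is free to change the K\"ahler class. For uniruled manifolds the answer has long been known to be negative \cite{Le,BB}. The remaining case is the following.

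\begin{ques}\label{q1}
Does every non-uniruled projective manifold, or at least every manifold of general type, admit a cscK metric in some K\"ahler class?
\end{ques}

There is a good deal of positive evidence. The answer is yes when $K_X$ is nef, by Jian--Shi--Song \cite{JSS} in the semiample case and by Sj\"ostr\"om Dyrefelt \cite{SD22} and Song \cite{So} in general. By Arezzo--Pacard \cite{AP}, it remains yes after blowing up points, and so it is yes for all surfaces. The existence of cscK metrics on suitably chosen birational models is the subject of \cite{SD26}. Ross \cite{Ro} found unstable polarisations on surfaces of general type, but those surfaces are cscK in other classes.

We answer Question \ref{q1} in the negative in every dimension $n\ge3$.

\begin{defn}\label{polyhedral}
A projective manifold $X$ has a \textbf{polyhedral K\"ahler cone} if there are finitely many irreducible curves $\Gamma_i\subset X$ such that a class $\alpha\in H^{1,1}(X,\R)$ is K\"ahler precisely when $\alpha\cdot\Gamma_i>0$ for all $i$.
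\end{defn}

This holds, for instance, for all Fano manifolds and whenever $h^{1,1}(X)=1$.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $X$ be a projective manifold of dimension $n\ge3$ with a polyhedral K\"ahler cone, and let $R\ge0$. There is a birational morphism $\hat X\to X$ from a projective manifold with the following properties.
\begin{enumerate}
\item $((\hat X,L);B)$ is log $K$-unstable for every ample $\Q$-divisor $L$ and every effective $\R$-divisor $B$ with $B\cdot L^{n-1}\le R\,(L^n)^{(n-1)/n}$.
\item No K\"ahler class on $\hat X$ contains a cscK metric, or an extremal K\"ahler metric.
\item If an ample line bundle $L$ on $\hat X$ admits a cscK cone metric of angle $2\pi\beta\le2\pi$ along a smooth $D\in|kL|$, then $k(1-\beta)(L^n)^{1/n}>R$.
\end{enumerate}
\end{thm}

\begin{cor}[Corollary \ref{kodaira}]
For every $n\ge3$ and every $\kappa\in\{-\infty,0,1,\dots,n\}$, there is a simply connected projective $n$-fold of Kodaira dimension $\kappa$ which admits no extremal K\"ahler metric.
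\end{cor}

\begin{rem}
As far as we know, these are the first non-uniruled examples. The third item of Theorem \ref{intro main} shows that the divisor in \cite[Theorem 1.10]{AHZ} can be forced to have large degree for all polarisations at once.
\end{rem}

Our second result concerns the sign of the scalar curvature. Yau \cite{Yau} proved that a K\"ahler metric of positive total scalar curvature forces all plurigenera to vanish. A projective manifold with such a metric is in fact uniruled; see Heier--Wong \cite{HW}, and compare Miyaoka--Mori \cite{MM}. The converse is a well-known problem in this circle of ideas.

\begin{ques}\label{q2}
Does every uniruled projective manifold admit a K\"ahler metric of positive scalar curvature, or at least of positive total scalar curvature?
\end{ques}

For surfaces the answer is yes, the last cases being due to Brown \cite{Br}. In all dimensions there are positive answers if one allows Hermitian metrics \cite{Yang} or, for the total scalar curvature, balanced metrics \cite{CRS}. Sha \cite{Sha} has given a criterion for positive scalar curvature in a fixed K\"ahler class. We show that both parts of Question \ref{q2} fail, even for rational manifolds. We know of no earlier counterexample.

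\begin{thm}[Theorem \ref{total}]\label{intro total}
For every $n\ge3$ and $R>0$, there is a rational projective manifold $X$ of dimension $n$ such that
\[
K_X\cdot\Omega^{n-1}\ge R\,(\Omega^n)^{(n-1)/n}
\]
for every K\"ahler class $\Omega$. In particular, every K\"ahler metric on $X$ has negative total scalar curvature.
\end{thm}

\begin{rem}
The scalar curvature is a positive multiple of the average of the holomorphic sectional curvature. So these rational manifolds carry no K\"ahler metric of nonnegative holomorphic sectional curvature either.
\end{rem}

Both theorems rest on the same observation. After an ordinary blow-up, the exceptional divisor can be made as small as one likes, and one recovers the geometry of the original manifold. From dimension three on there are modifications for which this is impossible, because the K\"ahler condition bounds the size of one divisor \emph{from below} in terms of another. For Theorem \ref{intro main} we use a local model which imposes an inequality $b\le2b'$ between the sizes of two exceptional divisors. A cycle of such inequalities confines the whole K\"ahler cone to an unstable region.

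Several ingredients have classical sources. Hironaka \cite{Hi} obtained numerical relations by modifying a threefold at the crossing points of curves. Our local models are of the same kind as Oda's non-factorisable toric morphisms \cite{Oda}. We bound sizes from above by a multisecant curve, as in Miranda's examples of small Seshadri constants \cite[Section 5.2]{Laz}. The destabilising test configuration is a deformation to the normal cone, as in Ross--Thomas \cite{RT} and \cite[Section 4.5]{AHZ}. The tower of blow-ups in Section \ref{sctotal} is similar to Reid's pagoda \cite{Re}.

\begin{rem}
Our proof of Theorem \ref{intro main} needs the polyhedral hypothesis, and we do not know whether the theorem holds without it. We also make no claim about deformations of the manifolds constructed here.
\end{rem}

\medskip
\noindent\textbf{Organisation of the paper.} Section \ref{screview} recalls log $K$-semistability and the slope inequality. In Section \ref{scmod} we construct $\hat X$ and estimate all of its K\"ahler classes. Theorem \ref{intro main} is proved in Section \ref{scinst}. Section \ref{sctotal}, which can be read independently, proves Theorem \ref{intro total}.

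\medskip
\noindent\textbf{Notation.} We work over $\C$. Divisors are identified with their classes in $H^{1,1}(\,\cdot\,,\R)$, and pullbacks are usually omitted. We write $\eta\preceq\eta'$ when $\eta'-\eta$ is pseudoeffective. This relation is preserved by intersecting with nef classes. In particular, if $L\preceq L'$ and $L,L',M$ are nef on an $n$-fold, then $L^j\cdot M^{n-j}\le (L')^j\cdot M^{n-j}$ for all $j$.

\section{Review of log $K$-stability}\label{screview}

\subsection{Log $K$-semistability and cscK cone metrics}

Let $X$ be a projective $n$-fold, $L$ an ample $\Q$-divisor and $B$ an effective $\R$-divisor. We put
\[
\ul S_B:=-n\,\frac{(K_X+B)\cdot L^{n-1}}{L^n}.
\]
Let $(\mathcal X,\mathcal L)$ be a normal ample test configuration for $(X,L)$, compactified over $\PP^1$, and let $\mathcal B$ be the closure of $B\times\C^*$. Up to a positive normalising factor, the \textbf{log Donaldson--Futaki invariant} is
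\begin{equation}\label{DF}
DF(\mathcal X,\mathcal B,\mathcal L)=(K_{\mathcal X/\PP^1}+\mathcal B)\cdot\mathcal L^n+\frac{\ul S_B}{n+1}\,\mathcal L^{n+1};
\end{equation}
see \cite{OS,BHJ}. We call $((X,L);B)$ \textbf{log $K$-semistable} if this is always nonnegative, and \textbf{log $K$-unstable} otherwise.

The following three results are the only analysis that we use.

\begin{thm}\label{analysis}\
\begin{enumerate}
\item \emph{(Donaldson \cite{Do})} If the class of $L$ contains a cscK metric, then $((X,L);0)$ is log $K$-semistable.
\item \emph{(Aoi--Hashimoto--Zheng \cite[Theorem 1.2]{AHZ})} If the class of $L$ contains a cscK cone metric of angle $2\pi\beta\in(0,2\pi]$ along a smooth divisor $D$, then $((X,L);(1-\beta)D)$ is log $K$-semistable.
\item \emph{(LeBrun--Simanca \cite{LS})} The K\"ahler classes which contain an extremal metric form an open subset of $H^{1,1}(X,\R)$.
\end{enumerate}
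\end{thm}

\subsection{Deformation to the normal cone}

We need the slope inequality of Ross--Thomas in the following form.

\begin{lem}\label{slope}
Let $\mathfrak b\subset\cO_X$ be a nonzero proper ideal. Let $\tilde X\to X$ be a smooth projective modification with $\mathfrak b\cdot\cO_{\tilde X}=\cO(-G)$, and put $L_x:=L-xG$. Let $c>0$ be rational, and suppose that $L_x$ is nef for some $x>c$. Then there is a normal ample test configuration with
\[
DF(\mathcal X,\mathcal B,\mathcal L)\le n\int_0^c\Theta(x)\,dx-\ul S_B\int_0^c(L^n-L_x^n)\,dx,
\]
where
\[
\Theta(x):=(K_{\tilde X}+G)\cdot L_x^{n-1}-K_{\tilde X}\cdot L^{n-1}.
\]
\end{lem}

\begin{proof}
Let $\mathcal X$ be the normalised blow-up of $X\times\PP^1$ along $\mathfrak b+(t)$, with exceptional Cartier divisor $\mathcal P$, and let $\mathcal L=L-c\mathcal P$. Since $c$ is less than the Seshadri constant of $\mathfrak b$, the class $\mathcal L$ is ample over $\PP^1$ \cite[Proposition 4.1]{RT}.

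As $L^n\cdot\mathcal B=0$, we have
\[
\mathcal B\cdot\mathcal L^n=-c\sum_{i=0}^{n-1}\mathcal B\cdot\mathcal P\cdot L^i\cdot\mathcal L^{n-1-i}\le0,
\]
because $\mathcal B\cdot\mathcal P$ is an effective cycle in the central fibre.

By the projection formula, the other terms of \eqref{DF} can be computed on the blow-up $\mathcal X'$ of $\tilde X\times\PP^1$ along $G\times\{0\}$. Locally $\mathcal X'$ is a hypersurface $g=tw$ or $t=gw$, where $g$ is an equation of $G$. It is therefore normal, it dominates $\mathcal X$, and $K_{\mathcal X'/\PP^1}=K_{\tilde X}+\mathcal P$. Its central fibre is the sum of $\mathcal P$ and a copy of $\tilde X$, on which $\mathcal P$ restricts to $G$. Hence
\begin{align*}
\mathcal P\cdot(L-x\mathcal P)^n&=L^n-L_x^n=n\int_0^xG\cdot L_y^{n-1}\,dy,\\
\mathcal P\cdot K_{\tilde X}\cdot(L-x\mathcal P)^{n-1}&=K_{\tilde X}\cdot(L^{n-1}-L_x^{n-1}).
\end{align*}
Integrating in $x$ gives
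\[
\mathcal L^{n+1}=-(n+1)\int_0^c(L^n-L_x^n)\,dx,\qquad
K_{\mathcal X'/\PP^1}\cdot\mathcal L^n=n\int_0^c\Theta(x)\,dx.\qedhere
\]
\end{proof}

\section{Modifications with a narrow K\"ahler cone}\label{scmod}

From now on $n\ge3$. We fix a rational number $\rho$, depending only on $n$, with
\begin{equation}\label{rho}
1<\rho<2,\qquad \rho^{\,n-1}>2^{\,n-2}.
\end{equation}

\subsection{Two toric models of a node}

Toric modifications of $\C^n$ correspond to subdivisions of the orthant $\R^n_{\ge0}$. We write $E_w$ for the divisor attached to a primitive integral vector $w$. Let $e_1,\dots,e_n$ be the standard basis, and put
\[
\mathbf e:=e_1+\dots+e_n,\qquad u_i:=\mathbf e-e_i.
\]
Thus $E_{\mathbf e}$ is obtained by blowing up the origin, and $E_{u_i}$ by blowing up the $i$-th coordinate axis.

\begin{lem}\label{toric}
There are smooth projective toric modifications $U'\to\C^n$ and $U''\to\C^n$ with the following properties.
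\begin{enumerate}
\item Over $\C^n\setminus\{0\}$, $U'$ is the blow-up of the first three axes and $U''$ is the blow-up of the first two. The divisor $E_{\mathbf e}$ appears on $U''$.
\item There are exceptional $\Q$-divisors $F'$ on $U'$ and $F''$ on $U''$ such that $-F'$ and $-F''$ are relatively ample. Both have coefficient $1$ along $E_{u_1}$ and $E_{u_2}$, and $F'$ has coefficient $\rho$ along $E_{u_3}$.
\item Let $F$ be an exceptional $\R$-divisor on $U'$ or $U''$ with $-F$ relatively nef. Suppose that $F$ has the same coefficient $b$ along $E_{u_1}$ and $E_{u_2}$. Then, for every primitive $w\in\mathbb Z^n_{\ge0}$, the pullback of $F$ satisfies
\[
0\le\operatorname{ord}_{E_w}F\le2b\max_iw_i.
\]
In particular, on $U'$ the coefficient of $F$ along $E_{u_3}$ is at most $2b$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P\subset\R^n_{\ge0}$ be the polyhedron given by $\langle u_1,x\rangle\ge1$ and $\langle u_2,x\rangle\ge1$, and put
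\[
P':=P\cap\{\langle u_3,x\rangle\ge\rho\},\qquad P'':=P\cap\{\langle\mathbf e,x\rangle\ge3/2\}.
\]
Since $e_3\in P\setminus P''$, the vector $\mathbf e$ spans a ray of the normal fan of $P''$.

When $x_i$ is large, the only added inequality that can fail is the one involving $u_i$, if it is present. So on the $i$-th facet of the orthant, each normal fan is either the star subdivision at $u_i$ or the trivial subdivision. In particular it is smooth there.

At the point $(1,1,0,\dots,0)$ the inequalities involving $u_1$ and $u_2$ are equalities, while the third added inequality is strict. The nearby points with $x_3,\dots,x_n>0$ and $x_1=x_2=1-\sum_{i\ge3}x_i$ fill an open part of a face of codimension two. Hence both normal fans contain the cone spanned by $u_1$ and $u_2$. This cone is smooth.

Every fan has a smooth projective refinement which keeps all of its smooth cones \cite[Theorem 11.1.9]{CLS}. Let $U'$ and $U''$ be given by such refinements. Then (1) holds, and all new divisors lie over the origin. Each polyhedron defines a relatively ample $\Q$-divisor on its own toric variety. Pulling it back, and perturbing by a small divisor over the origin, gives (2).

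For (3), let $\psi$ be the function on the orthant which is linear on each cone of the fan and satisfies $\psi(w)=\operatorname{ord}_{E_w}F$. Relative nefness of $-F$ means that $\psi$ is concave, so $\psi(v+v')\ge\psi(v)+\psi(v')$. As $\psi(e_i)=0$, the function $\psi$ is nonnegative and nondecreasing in each variable. Since $u_1$ and $u_2$ span a cone of the fan,
\[
\psi(u_1+u_2)=2b.
\]
Finally $u_1+u_2=(1,1,2,\dots,2)$, so $w\le(\max_iw_i)(u_1+u_2)$ in each coordinate.
\end{proof}

Let $r\ge2$. We call a curve germ in $(\C^n,0)$ an \textbf{$r$-star} if it consists of $r^{n-1}$ smooth branches, with tangent directions $(\zeta_1:\dots:\zeta_{n-1}:1)$, where $\zeta_i^r=1$. Near the open orbit of $E_{\mathbf e}$, the variety $U''$ agrees with the blow-up of the origin. So the strict transform of an $r$-star in $U''$ is smooth, and meets the central fibre transversally at $r^{n-1}$ points of this orbit.

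\begin{lem}\label{star}
There is $\eps_0>0$, depending only on $n$, with the following property. Blow up $U''$ along the strict transform of an $r$-star, with exceptional divisor $E$. Then $-F''-bE$ is ample on the central fibre for $0<b\le\eps_0/r$.
\end{lem}

\begin{proof}
The only component of the central fibre which changes is the toric variety $E_{\mathbf e}$. It is blown up at the $r$-torsion points of its torus. Let $M:=-F''|_{E_{\mathbf e}}$. Choose $\eps_0$ such that $M-\eps E^1$ is ample for $0<\eps\le\eps_0$, where $E^1$ is the exceptional divisor of the blow-up of $E_{\mathbf e}$ at the identity of the torus.

The $r$-th power map of the torus extends to a finite endomorphism of $E_{\mathbf e}$, which is \'etale over the torus and multiplies $M$ by $r$. It induces a finite morphism between the two blow-ups. This morphism pulls $M-\eps E^1$ back to $rM-\eps E$, which is therefore ample.
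\end{proof}

\subsection{A cycle of curves}\label{sccurves}

Let $X$ and $\Gamma_i$ be as in Definition \ref{polyhedral}, and fix a very ample divisor $H$. The K\"ahler cone contains no line, so no nonzero class vanishes on all the $\Gamma_i$. Hence $H^{1,1}(X,\R)$ is spanned by divisors.

The construction depends on two large integers $N$ and $m$, to be chosen in this order. We put
\begin{equation}\label{rk}
r:=\lfloor\eps_0\rho^{N-1}\rfloor,\qquad k:=r^{n-1},
\end{equation}
and assume that $N\ge3$ and $r\ge2$.

Let $\Sigma$ be the intersection of $n-2$ general hypersurfaces of large degree containing all the $\Gamma_i$. This is an irreducible surface. It is smooth off $\bigcup\Gamma_i$ and at a general point of each $\Gamma_i$, so it has finitely many singular points.

Choose a point $p_N\in\Sigma\setminus\bigcup\Gamma_i$ and distinct points $o,p_1,\dots,p_{N-1}\in X\setminus\Sigma$. We call these the \textbf{marked points}. At each of them fix a basis $e_1,\dots,e_n$ of the tangent space, in such a way that $e_1,e_2$ span the tangent plane of $\Sigma$ at $p_N$. By a \textbf{node} we mean two smooth branches tangent to $e_1$ and $e_2$.

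We choose irreducible curves $Z_1,\dots,Z_{N+1}$ which are smooth and pairwise disjoint away from the marked points. Their branches at the marked points are exactly the following.
\begin{itemize}
\item At $p_j$, for $1\le j\le N$, the curve $Z_{j+1}$ has a node, and $Z_j$ has one smooth branch tangent to $e_3$.
\item At $o$, the curve $Z_1$ has a node, and $Z_N$ is an $r$-star.
\end{itemize}

For $j\le N$, we take $Z_j$ to be the intersection of $n-1$ general hypersurfaces of large degree with prescribed initial forms at the marked points. These forms are
\[
(x_1x_2,x_3,\dots,x_n),\qquad(x_i)_{i\ne3},\qquad(x_i^r-x_n^r)_{i<n}
\]
for a node, a smooth branch and an $r$-star respectively, and nonzero constants at the other marked points. The corresponding linear systems are very ample off the marked points. By Bertini's theorem $Z_j$ is irreducible and smooth there. Since $n\ge3$, it also avoids any given curve there. Each of $Z_1,\dots,Z_N$ contains a marked point outside $\Sigma$, so it meets $\Sigma$ in a finite set. These $N$ curves are fixed once $N$ is fixed.

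We take $Z_{N+1}\subset\Sigma$ to be a general member of $|mH|_\Sigma|$ with a node at $p_N$. For large $m$ it has the required properties, and
\begin{equation}\label{secant}
Z_{N+1}\text{ meets each }\Gamma_i\text{ in at least }m\text{ distinct points.}
\end{equation}

\subsection{The manifold $\hat X$}

Smooth branches with linearly independent tangents become coordinate axes in suitable local analytic coordinates. We choose such coordinates for the three branches at each $p_j$, and for the two branches of $Z_1$ at $o$, compatibly with the fixed tangent bases. We define $\pi\colon\hat X\to X$ as follows.
\begin{itemize}
\item Away from the marked points, it is the blow-up of $Z_1\cup\dots\cup Z_{N+1}$.
\item Near each $p_j$, it is $U'\to\C^n$.
\item Near $o$, it is $U''\to\C^n$, followed by the blow-up of the strict transform of $Z_N$.
\end{itemize}
By Lemma \ref{toric}(1) these glue to a compact complex manifold. The exceptional prime divisors are one divisor $E_j$ over each $Z_j$, and some divisors over the marked points. Their number and their discrepancies do not depend on $m$.

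\begin{prop}\label{projective}
The manifold $\hat X$ is projective.
\end{prop}

\begin{proof}
Consider the exceptional $\Q$-divisor which has coefficient $\rho^{1-j}$ along $E_j$, equals $\rho^{-j}F'$ near $p_j$, and equals $F''+\rho^{1-N}E_N$ near $o$. These prescriptions agree by Lemma \ref{toric}(2). By \eqref{rk} we have $\rho^{1-N}\le\eps_0/r$. So Lemmas \ref{toric}(2) and \ref{star} show that the negative of this divisor is ample on every fibre of $\pi$. Thus $\pi$ is a projective morphism.
\end{proof}

\subsection{Estimates for all K\"ahler classes}

Every class on $\hat X$ can be written uniquely as
\[
L=\pi^*\alpha-F,
\]
with $\alpha\in H^{1,1}(X,\R)$ and $F$ an exceptional $\R$-divisor. We write $b_j$ for the coefficient of $F$ along $E_j$.

\begin{lem}\label{chain}
Let $L$ be a K\"ahler class on $\hat X$. Then $F\ge0$, and
\[
0<b_j\le2b_{j+1}\quad(1\le j\le N),\qquad m\,b_{N+1}<\min_i\alpha\cdot\Gamma_i.
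\]
Moreover, the push-forward of $F$ to the model $U''$ at $o$ satisfies the conclusion of Lemma \ref{toric}(3) with $b=b_1$.
\end{lem}

\begin{proof}
The degree of $L$ on a line in a general fibre of $E_j\to Z_j$ is $b_j$, so $b_j>0$. At $p_j$, the two branches of the node belong to the same irreducible curve $Z_{j+1}$. So $F$ has the same coefficient $b_{j+1}$ along both, and Lemma \ref{toric}(3) gives $b_j\le2b_{j+1}$.

At $o$, let $F_1$ be the push-forward of $F$ to $U''$, so that $F=F_1+b_NE_N$ there. A compact curve $\gamma\subset U''$ is not contained in the strict transform of $Z_N$. Its strict transform $\hat\gamma$ therefore satisfies
\[
-F_1\cdot\gamma=L\cdot\hat\gamma+b_NE_N\cdot\hat\gamma>0.
\]
Hence Lemma \ref{toric}(3) applies to $F_1$. At every marked point that lemma also gives $F\ge0$.

Finally, let $\hat\Gamma_i$ be the strict transform of $\Gamma_i$. By \eqref{secant},
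\[
0<L\cdot\hat\Gamma_i\le\alpha\cdot\Gamma_i-m\,b_{N+1}.\qedhere
\]
\end{proof}

We call a K\"ahler class $L$ \textbf{normalised} if $\min_i\alpha\cdot\Gamma_i=1$. By Lemma \ref{chain}, every K\"ahler class has a normalised multiple. We put $c_0:=1/\max_iH\cdot\Gamma_i$. The polyhedral hypothesis then gives
\begin{equation}\label{alpha}
\alpha-c_0H\text{ is nef for every normalised }L.
\end{equation}
In what follows, $A$ denotes positive constants which may depend on $N$ and on the choices made before $m$, but \emph{not} on $m$ or $L$.

\begin{prop}\label{estimates}
Let $m$ be sufficiently large. Every normalised K\"ahler class $L$ on $\hat X$ has the following properties.
\begin{enumerate}
\item All coefficients of $F$ are at most $A/m$.
\item $L^n\ge(c_0/2)^n$ and $K_{\hat X}\cdot L^{n-1}\le A\,L^n$.
\item $L\cdot\gamma\ge\frac{c_0}2H\cdot\gamma$ for every irreducible curve $\gamma\subset\hat X$ such that $\pi(\gamma)$ is a curve through $o$.
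\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{chain} gives $b_j\le2^N/m$ for all $j$. The remaining coefficients are bounded by Lemma \ref{toric}(3). This proves (1).

Fix $d$, independent of $m$, such that the ideals of $\Sigma$, of $Z_1,\dots,Z_N$ and of the marked points are globally generated after twisting by $dH$. Since $Z_{N+1}\subset\Sigma$, the image of every exceptional prime divisor $E$ lies in a member of $|dH|$. Hence $E\preceq dH$. By (1) and \eqref{alpha}, for large $m$ we get
\[
L\succeq(c_0-A/m)H\succeq\tfrac{c_0}2H.
\]
The discrepancies are bounded, so also $K_{\hat X}\preceq AH\preceq AL$. This proves (2).

For (3) we show that $E\cdot\gamma\le dH\cdot\gamma$ for every exceptional prime divisor $E$. It suffices to find $\Delta\in|dH|$ such that $\pi^*\Delta-E$ is effective and does not contain $\gamma$. Note that $\pi(\gamma)\not\subset\Sigma$, because $o\notin\Sigma$.

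If $\pi(E)\ne\pi(\gamma)$, we take $\Delta$ containing $\pi(E)$ but not $\pi(\gamma)$. Otherwise $E=E_j$ and $\pi(\gamma)=Z_j$ for some $j\le N$. Over a general point of $Z_j$, the morphism $\pi$ is the blow-up of $Z_j$. So a general $\Delta$ containing $Z_j$ has the required property.

Together with (1) and \eqref{alpha}, this gives $L\cdot\gamma\ge(c_0-A/m)H\cdot\gamma$.
\end{proof}

\section{Results on instability}\label{scinst}

\subsection{Statement of the results}

\begin{thm}\label{main}
Let $X$ be a projective manifold of dimension $n\ge3$ with a polyhedral K\"ahler cone, and let $R\ge0$. Let $N$ be large in terms of $n$, and then let $m$ be sufficiently large. Then the projective manifold $\hat X$ has the following properties.
\begin{enumerate}
\item $((\hat X,L);B)$ is log $K$-unstable for every ample $\Q$-divisor $L$ and every effective $\R$-divisor $B$ with $B\cdot L^{n-1}\le R\,(L^n)^{(n-1)/n}$.
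\item $\hat X$ admits no extremal K\"ahler metric.
\item If an ample line bundle $L$ admits a cscK cone metric of angle $2\pi\beta\le2\pi$ along a smooth $D\in|lL|$, then $l(1-\beta)(L^n)^{1/n}>R$.
\end{enumerate}
\end{thm}

\subsection{The local computation}

We shall apply Lemma \ref{slope} to the ideal $\mathfrak m_o\cdot\cO_{\hat X}$, where $\mathfrak m_o$ is the maximal ideal of $o$.

Fix a smooth projective toric modification $\tilde U\to U''$ which dominates the blow-up of the origin and is an isomorphism over $\C^n\setminus\{0\}$. Choose an integer $\mu$ such that $2\sum_iw_i\le\mu$ for every divisor $E_w\subset\tilde U$. Both $\tilde U$ and $\mu$ depend only on $n$. By \eqref{rho} and \eqref{rk}, we may now fix $N$ so large that
\begin{equation}\label{choiceN}
k\cdot2^{-(N-1)(n-2)}\ge2(\mu+1)^n.
\end{equation}

Let $\tilde X\to\hat X$ be obtained by using $\tilde U$ in place of $U''$ at $o$. Write $\mathfrak m_o\cdot\cO_{\tilde X}=\cO(-G)$. The support of $G$ is the fibre over $o$, and $-G$ is nef over $X$. As $G$ is the pullback of the exceptional divisor of the blow-up of $o$, we have $G\cdot(-G)^{n-1}=1$, and $H-G$ is nef.

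We keep the names $E_1$ and $E_N$ for the strict transforms of these divisors in $\tilde X$. Let $L$ be a normalised K\"ahler class. Near the support of $G$ we have
\begin{equation}\label{local}
\begin{aligned}
K_{\tilde X}&=K_X+(n-2)(E_1+E_N)+\Xi,&\qquad&0\le\Xi\le\mu G,\\
F&=b_1E_1+b_NE_N+F_o,&&0\le F_o\le\mu b_1G.
\end{aligned}
\end{equation}
Indeed, a divisor $E_w$ over the origin has discrepancy $\sum_iw_i-1$, and has coefficient at least one in $G$. The bound on $F_o$ follows from the last assertion of Lemma \ref{chain}.

\begin{lem}\label{theta}
Let $m$ be large, let $L$ be normalised, and let $0\le x\le c_0/2$. Then $L_x=L-xG$ is nef, and
\begin{align}
0\le L^n-L_x^n&\le(\mu b_1+x)^n,\label{volume}\\
\Theta(x)&\le(\mu+1)(\mu b_1+x)^{n-1}-(n-1)(n-2)\,k\,b_N^{\,n-2}\,x.\label{thetabound}
\end{align}
\end{lem}

\begin{proof}
Let $\gamma\subset\tilde X$ be an irreducible curve. If $\gamma$ is contracted in $X$, or if its image misses $o$, then $-G\cdot\gamma\ge0$. Otherwise Proposition \ref{estimates}(3) gives
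\[
L_x\cdot\gamma\ge(c_0/2-x)H\cdot\gamma\ge0.
\]
So $L_x$ is nef.

We next claim that
\begin{equation}\label{Gvol}
0\le G\cdot L_x^{n-1}\le(\mu b_1+x)^{n-1}.
\end{equation}
Put $Q:=-(\mu b_1+x)G$ and $G':=\mu b_1G-F_o\ge0$. On the support of $G$ the class $Q$ is nef, and $L_x-Q$ is numerically equal to $G'-b_1E_1-b_NE_N$. Hence
\[
G\cdot(L_x^{n-1}-Q^{n-1})=\sum_{i=0}^{n-2}G\cdot(G'-b_1E_1-b_NE_N)\cdot L_x^i\cdot Q^{n-2-i}.
\]
The terms containing $G'$ are nonpositive, because $G'$ is effective and $-G$, $L_x$, $Q$ are nef on its support. The terms containing $E_1$ or $E_N$ are also nonpositive, because $G\cdot E_1$ and $G\cdot E_N$ are effective cycles in the support of $G$. Since $G\cdot Q^{n-1}=(\mu b_1+x)^{n-1}$, the claim follows. Integrating it gives \eqref{volume}.

It remains to estimate
\[
\Theta(x)=G\cdot L_x^{n-1}+K_{\tilde X}\cdot(L_x^{n-1}-L^{n-1}).
\]
For any divisor $E$ we have
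\[
E\cdot(L_x^{n-1}-L^{n-1})=-x\sum_{i=0}^{n-2}E\cdot G\cdot L_x^i\cdot L^{n-2-i}.
\]
This vanishes for the pullback of $K_X$ and for divisors disjoint from $G$. It is nonpositive for $E=E_1$. The cycle $E_N\cdot G$ consists of $k$ copies of $\PP^{n-2}$, one for each branch of the star. On each of them $L$ has degree $b_N$ and $G$ is trivial. So
\[
E_N\cdot(L_x^{n-1}-L^{n-1})=-(n-1)\,k\,b_N^{\,n-2}\,x.
\]
Finally,
\[
\Xi\cdot(L_x^{n-1}-L^{n-1})\le\Xi\cdot L_x^{n-1}\le\mu\,G\cdot L_x^{n-1}.
\]
Adding up these terms by \eqref{local}, and using \eqref{Gvol}, we obtain \eqref{thetabound}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of (1) in Theorem \ref{main}]
The hypothesis on $B$ and the conclusion are unchanged if $L$ is multiplied by a positive rational number. So we may assume that $L$ is normalised. By Proposition \ref{estimates}(2),
\[
-\ul S_B\le nA+nR\,(L^n)^{-1/n}\le A(1+R).
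\]
By Proposition \ref{estimates}(1), $b_1\le A/m<c_0/2$ for large $m$. Hence Lemma \ref{slope} applies with the rational number $c=b_1$.

Lemma \ref{chain} gives the lower bound $b_N\ge2^{-(N-1)}b_1$. We insert it in \eqref{thetabound} and use $(n-1)(n-2)\ge2$. With \eqref{choiceN}, this gives
\[
\int_0^{b_1}\Theta(x)\,dx\le\Bigl((\mu+1)^n-k\cdot2^{-(N-1)(n-2)}\Bigr)b_1^n\le-(\mu+1)^nb_1^n.
\]
By \eqref{volume},
\[
0\le\int_0^{b_1}(L^n-L_x^n)\,dx\le(\mu+1)^nb_1^{n+1}.
\]
The test configuration of Lemma \ref{slope} therefore satisfies
\[
DF(\mathcal X,\mathcal B,\mathcal L)\le(\mu+1)^nb_1^n\left(-n+\frac{A(1+R)}m\right).
\]
The constant $A$ depends on neither $m$ nor $L$. So a single large value of $m$ makes the right-hand side negative for all $L$ and $B$.
\end{proof}

\begin{proof}[Proof of (2) and (3) in Theorem \ref{main}]
We first show that every compact connected group of automorphisms of $\hat X$ is trivial. Being connected, such a group descends to $X$ and preserves $Z_N=\pi(E_N)$. It fixes the singular point $o$ of $Z_N$, and each of the $k\ge4$ points over $o$ in the normalisation of $Z_N$. It therefore acts trivially on $Z_N$. The tangents to the branches of $Z_N$ span $T_oX$, so the group acts trivially on $T_oX$. Being compact, it is trivial.

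The scalar curvature of an extremal metric is the potential of a holomorphic Killing field, and such a field generates a compact torus. So every extremal metric on $\hat X$ is cscK.

Suppose that one exists. The space $H^{1,1}(\hat X,\R)$ is spanned by divisors. By Theorem \ref{analysis}(3), some rational ample class then contains an extremal metric, which is again cscK. This contradicts Theorem \ref{analysis}(1) and item (1) with $B=0$, and proves (2).

Item (3) follows from Theorem \ref{analysis}(2) and item (1), applied to $B=(1-\beta)D$.
\end{proof}

\subsection{Examples in every Kodaira dimension}

\begin{cor}\label{kodaira}
For every $n\ge3$ and every $\kappa\in\{-\infty,0,1,\dots,n\}$, there is a simply connected projective $n$-fold of Kodaira dimension $\kappa$ which admits no extremal K\"ahler metric.
\end{cor}

\begin{proof}
The fundamental group and the Kodaira dimension are birational invariants of projective manifolds. So it suffices to find a simply connected $X$ of Kodaira dimension $\kappa$ with a polyhedral K\"ahler cone.

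For $\kappa=-\infty$, $0$, $n$, take a smooth hypersurface in $\PP^{n+1}$ of degree $1$, $n+2$, $n+3$ respectively.

For $1\le\kappa\le n-1$, take a general hypersurface of bidegree $(\kappa+2,n+2-\kappa)$ in $\PP^\kappa\times\PP^{n+1-\kappa}$. If $\kappa=1$, require it to contain a line $\PP^1\times\{\mathrm{pt}\}$. It is still smooth, because its normal derivative along this line is a general section of $\cO(3)^{\oplus n}$, which has no zeros. We have $K_X=\cO(1,0)$, so the Kodaira dimension is $\kappa$. By the Lefschetz theorem, $X$ is simply connected and $h^{1,1}(X)=2$. Each of the two projections contracts a curve, and these two curves cut out the K\"ahler cone.
\end{proof}

\section{Results on total scalar curvature}\label{sctotal}

\subsection{Statement of the result}

The total scalar curvature of a K\"ahler metric in the class $\Omega$ is a positive multiple of $-K_X\cdot\Omega^{n-1}$.

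\begin{thm}\label{total}
For every $n\ge3$ and $R>0$, there is a rational projective manifold $X$ of dimension $n$ such that $K_X\cdot\Omega^{n-1}\ge R\,(\Omega^n)^{(n-1)/n}$ for every K\"ahler class $\Omega$.
\end{thm}

The manifold $X$ will be birational to $\PP^n$ but will not dominate it. We fix coprime integers $a,a'$ with $a'\ge n$ and $a>2a'+2$.

\subsection{A rational manifold of Picard number two}

Let $T$ be the bundle of rank one quotients of $\cO\oplus\cO(a)\oplus\cO(a')$ over $\PP^n$. Let $H$ be the pullback of the hyperplane class, and $\xi$ the tautological class. The splitting gives sections $y$ of $\xi-aH$ and $y'$ of $\xi-a'H$. The class $\xi$ is base point free, and the curves on which it has degree zero are those in the section $\{y=y'=0\}\cong\PP^n$. The class $\xi+H$ is very ample.

Let $Y\subset T$ be the intersection of two general members of $|\xi+H|$. It is a smooth $n$-fold. It meets a general fibre $\PP^2$ in one point, so $Y\to\PP^n$ is birational. By the Lefschetz theorem, $H^2(Y,\R)$ has basis $\xi,H$. By Bertini's theorem, the divisors
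\[
D:=Y\cap\{y=0\}\sim\xi-aH,\qquad D':=Y\cap\{y'=0\}\sim\xi-a'H
\]
are smooth and irreducible.

On the section $\{y=y'=0\}$, the two equations of $Y$ are general linear forms. So $D$ and $D'$ meet transversally along $\Lambda\cong\PP^{n-2}$, and
\[
\xi|_\Lambda=0,\qquad D|_\Lambda=\cO(-a),\qquad D'|_\Lambda=\cO(-a').
\]
We have $K_T=-3\xi+(a+a'-n-1)H$ and $\xi(\xi-aH)(\xi-a'H)=0$ on $T$. It follows that, on $Y$,
\begin{equation}\label{Ynumbers}
\begin{gathered}
K_Y+D=(a'-n+1)H,\\
H^n=1,\qquad\xi\cdot H^{n-1}=a+a'+2,\qquad D\cdot H^{n-1}=a'+2.
\end{gathered}
\end{equation}

\subsection{The Euclidean algorithm}

Suppose that a subvariety $\Lambda_i\cong\PP^{n-2}$ is the transversal intersection of two smooth divisors $D_i$ and $D_i'$, which restrict to $\cO(-q)$ and $\cO(-q')$ on it, with $q\ge q'\ge1$. We say that $\Lambda_i$ has \textbf{type} $\{q,q'\}$.

Blow up $\Lambda_i$, with exceptional divisor $\Phi_{i+1}$. If $q>q'$, let $\Lambda_{i+1}$ be the intersection of $\Phi_{i+1}$ with the strict transform of $D_i$. It maps isomorphically onto $\Lambda_i$. On it, $\Phi_{i+1}$ restricts to $\cO(-q')$ and the strict transform of $D_i$ restricts to $\cO(q'-q)$. So $\Lambda_{i+1}$ has type $\{q-q',q'\}$, and it is the negative section of the $\PP^1$-bundle $\Phi_{i+1}\to\Lambda_i$.

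We start from $\Lambda_0:=\Lambda$. Since $a$ and $a'$ are coprime, we reach some $\Lambda_{s-1}$ of type $\{1,1\}$. We blow it up as well, and call the result $W$. Then $\Phi_s\cong\PP^{n-2}\times\PP^1$, with normal bundle of degree $-1$ on each $\PP^{n-2}\times\{\mathrm{pt}\}$. Let $\gamma$ be a line in one of these, and let $\Phi_i^*$ be the total transform of $\Phi_i$ in $W$. The curve $\gamma$ maps isomorphically onto a line in each $\Lambda_i$. Therefore
\begin{equation}\label{gamma}
\xi\cdot\gamma=0,\qquad H\cdot\gamma=1,\qquad\Phi_i^*\cdot\gamma\le-1\quad(1\le i\le s).
\end{equation}

\begin{lem}\label{contract}
There are a projective manifold $X$ and a birational morphism $W\to X$ which contracts $\Phi_s$ onto its factor $\PP^1$ and is an isomorphism elsewhere.
\end{lem}

\begin{proof}
Let $W\to Y_0$ be the contraction defined by the base point free class $\xi$. The curves which it contracts are those in the strict transforms of $\Phi_1,\dots,\Phi_s$. Each centre $\Lambda_j$ is either a section of such a strict transform or disjoint from it. So these strict transforms are isomorphic to the $\Phi_i$, and we denote them by the same letters. Let $f_i$ be a fibre of $\Phi_i\to\Lambda_{i-1}$. The classes $f_1,\dots,f_s,\gamma$ are linearly independent, as one sees by intersecting with $H$ and the $\Phi_j^*$.

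The cone of curves of $\Phi_s$ is spanned by $f_s$ and $\gamma$. For $i<s$, the cone of curves of $\Phi_i$ is spanned by $f_i$ and a line in the negative section. An irreducible curve outside that section has a positive coefficient of $f_i$. In $W$, the negative section of $\Phi_i$ lies in some $\Phi_j$ with $j>i$.

By descending induction on $i$, the relative cone of curves of $W\to Y_0$ is therefore spanned by $f_1,\dots,f_s,\gamma$. Moreover, the irreducible curves in the extremal ray $\R_{\ge0}\gamma$ are exactly those in the fibres of $\Phi_s\to\PP^1$.

Adjunction gives $K_W\cdot\gamma=2-n<0$. By the contraction theorem \cite[Theorem 3.25]{KM}, this ray can be contracted to a normal projective variety $X$. The normal bundle of $\Phi_s$ is $\cO(-1)$ on the fibres $\PP^{n-2}$. Hence $X$ is smooth, by the criterion of Fujiki--Nakano \cite{FN}.
\end{proof}

\subsection{Proof of Theorem \ref{total}}

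\begin{proof}
The manifold $X$ of Lemma \ref{contract} is rational. Let $\Omega$ be a K\"ahler class on it. Its pullback $L$ to $W$ is nef and big, and $L\cdot\gamma=0$. Write
\[
L=b\,\xi-\eps H-\sum_{i=1}^sm_i\Phi_i^*.
\]
We have $m_i=L\cdot\Phi_i^*\cdot H^{n-2}\ge0$. The equation $L\cdot\gamma=0$ and \eqref{gamma} then give
\begin{equation}\label{epslower}
\eps\ge\sum_im_i\ge0.
\end{equation}
By the Khovanskii--Teissier inequality \cite[Section 1.6]{Laz} and \eqref{Ynumbers},
\begin{equation}\label{volupper}
0<(L^n)^{1/n}\le L\cdot H^{n-1}=b(a+a'+2)-\eps\le b(a+a'+2).
\end{equation}
In particular $b>0$.

Let $\tilde D\cong D$ be the strict transform of $D$ in $W$. The image of $\Lambda$ in $\PP^n$ lies in a pencil of hyperplanes, so $\Lambda\preceq H$ on $D$. Since $\xi|_D=\Lambda+a'H$, and the divisors $\Phi_i^*|_{\tilde D}$ are effective,
\[
L|_{\tilde D}\preceq\bigl(b(a'+1)-\eps\bigr)H.
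\]
As $L$ is nef, it follows from \eqref{Ynumbers} and \eqref{epslower} that
\begin{equation}\label{Dupper}
\eps\le b(a'+1),\qquad\tilde D\cdot L^{n-1}\le(a'+2)\bigl(b(a'+1)\bigr)^{n-1}.
\end{equation}

On $W$ we have $\xi\succeq aH$ and $\Phi_i^*\preceq\Phi_1^*\preceq H$. By \eqref{epslower} and \eqref{Dupper},
\[
L\succeq(ab-2\eps)H\succeq b(a-2a'-2)H.
\]
Therefore
\begin{equation}\label{Hlower}
H\cdot L^{n-1}\ge\bigl(b(a-2a'-2)\bigr)^{n-1}.
\end{equation}

Each centre $\Lambda_i$ has codimension two, and the strict transform of $D$ has multiplicity at most one along it. Hence
\[
K_W+\tilde D\succeq K_Y+D=(a'-n+1)H.
\]
By the projection formula, $K_X\cdot\Omega^{n-1}=K_W\cdot L^{n-1}$. Combining this with \eqref{Dupper} and \eqref{Hlower}, we get
\begin{equation}\label{final}
K_X\cdot\Omega^{n-1}\ge b^{n-1}\Bigl((a'-n+1)(a-2a'-2)^{n-1}-(a'+2)(a'+1)^{n-1}\Bigr).
\end{equation}
Choose $a'>R+n-1$, and let $a\to\infty$ through integers coprime to $a'$. For large $a$ the bracket in \eqref{final} exceeds $R\,(a+a'+2)^{n-1}$. This condition does not involve $\Omega$, so the theorem follows from \eqref{volupper}.
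\end{proof}

\begin{rem}
For $n=3$ and $(a,a')=(17,3)$, the bracket in \eqref{final} equals $81-80=1$, and $s=8$. This gives a rational threefold of Picard number nine on which every K\"ahler metric has negative total scalar curvature.
\end{rem}

\end{document}
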